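\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fH}{\mathfrak H}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sM}{\mathsf M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
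\setlist[enumerate]{label={\rm(\alph*)}}

\title[Hofstadter's Butterfly Is Typical]{Hofstadter's Butterfly Is Typical:\\ Zero-Measure Cantor Spectrum for Symmetric Magnetic Walks and Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider quantum walks and tight-binding Hamiltonians on $\Z^2$ in a uniform magnetic field, with any finite number of internal states and exponentially decaying hopping. We prove that a typical model with a rotation symmetry of order three, four, or six has Cantor spectrum of zero Lebesgue measure at every irrational flux. No smallness is assumed. Near Harper's operator and near the critical unitary almost Mathieu operator, the same holds for every self-dual model. We also obtain it for the self-dual kicked Harper model with kick strength at most $3/4$, and for Landau levels split by a weak cosine potential. The proofs rest on a two-variable version of Avila's global theory, which attaches a lattice polygon to a spectral parameter, and on an identity of Kotani type between the resolvents associated with the vertices of that polygon.
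\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A particle that hops between nearest neighbors of the square lattice in a uniform magnetic field has, at irrational flux, a spectrum that is a Cantor set of zero Lebesgue measure. This picture goes back to Azbel \cite{Azb} and Hofstadter \cite{Hof}, and it was proved by Last \cite{Las} and Avila--Krikorian \cite{AK}; see \cite{BJK1} for short proofs. It also appears in discrete time. Cedzich, Fillman, and Ong \cite{CFO}, extending \cite{FOZ}, derived the unitary almost Mathieu operator (UAMO) from a two-dimensional magnetic quantum walk and showed that its spectrum is a zero-measure Cantor set when its two coupling constants are equal and nonzero. The same phenomenon is known for the critical extended Harper model \cite{AJM,BJK2} and for graphene \cite{BHJ}.

Each of these models reduces to a second-order difference equation whose Lyapunov exponent can be computed exactly. A small amount of longer-range hopping destroys that structure. One would like to know whether the butterfly belongs to these particular formulas or is caused by the symmetry of the lattice. To our knowledge, the only result on zero measure that tolerates general symmetric perturbations is that of Helffer--Sj\"ostrand \cite{HS}. It applies near Harper's operator and requires all partial quotients of the flux to be large, a condition that holds on a null set. Recent work has settled many other questions at all irrational frequencies, such as Cantor spectrum for supercritical Schr\"odinger operators \cite{GJY} and the opening of gaps at critical coupling \cite{BF}; see also \cite{BFL,Yan} for the UAMO. Those results do not address the measure of the spectrum of a general two-dimensional model.

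The present paper shows that symmetry is the cause. First, we fix a rotation of the lattice of order at least three and consider all walks, or all Hamiltonians, that are invariant under it. Outside a negligible set of hopping amplitudes, the spectrum is a Cantor set of zero measure for all irrational fluxes simultaneously (Theorem~\ref{t:main}). Some exceptional set is necessary.

Next, we give an open condition under which a self-dual model is never exceptional (Theorem~\ref{t:criterion}). This removes the arithmetic restriction from the zero-measure statement of \cite{HS} and shows that the critical result of \cite{CFO} is stable. It also applies to the kicked Harper model, a standard example in quantum chaos whose Cantor spectrum has been studied numerically \cite{GKP,LMWG}, and to a Schr\"odinger operator in the plane (Theorem~\ref{t:examples}).

The first ingredient is a replacement for the Lyapunov exponent. We complexify both magnetic translations and take the Fuglede--Kadison determinant. Its logarithm is a convex, piecewise affine function of two variables with integer slopes, and the operator is invertible exactly where this function is differentiable (Theorem~\ref{t:global}). This is a two-variable form, for infinite range, of the theory of Avila \cite{Avi} and Avila--Jitomirskaya--Sadel \cite{AJS}. Its commutative model is the Ronkin function of an amoeba \cite{FPT}. The proof combines finite sections of positive operators, as in \cite{LT}, with Cartan-type estimates, as in \cite{GS}. The slopes at the origin span a polygon, and each vertex carries its own resolvent.

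The second ingredient is an identity in the spirit of Kotani's theory \cite{Kot}. At almost every spectral parameter, the sum of the resolvents at two opposite vertices is independent of the pair (Theorem~\ref{t:kotani}). Informally, each pair of parallel edges describes waves that travel along one lattice direction, and the identity says that waves with different directions cross without scattering. Rotation symmetry forces at least two directions. So a spectrum of positive measure requires a perfectly transparent crossing.

The main challenge is to show that a \emph{symmetric} perturbation destroys transparency. Such a perturbation acts on a crossing together with all its rotated copies, and the contributions could cancel. We move the spectral parameter off the unit circle, which displaces the crossing from the center of rotation, and then separate the copies by their growth rates. This step uses a finite-dimensional space of slowly growing solutions, an idea we take from the center dynamics of \cite{GJ,LWYZ}.

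The model and the results are in Section~\ref{s:model}. Section~\ref{s:global} develops the global theory, and Section~\ref{s:kotani} proves the identity. Section~\ref{s:selfdual} treats self-dual models, Section~\ref{s:crossing} shows that transparency is unstable, and Section~\ref{s:typical} proves the main theorem.

\section{Model and Results}\label{s:model}

\subsection{Setting}

Fix $d\ge1$ and a flux $\Phi\in\R$. For $n,n'\in\Z^2$ put $n\wedge n'=n_1n_2'-n_2n_1'$ and $\omega(n,n')=e^{-i\pi\Phi\, n\wedge n'}$. The magnetic translations on $\ell^2(\Z^2)\otimes\C^d$ are
\[
(T^n\psi)(x)=\omega(n,x)\psi(x-n),\qquad T^nT^{n'}=\omega(n,n')T^{n+n'}.
\]
We write $U=T^{e_1}$ and $V=T^{e_2}$. A \emph{series} is a formal sum $X=\sum_nX(n)T^n$ with $d\times d$ matrix coefficients. Series are multiplied whenever the resulting sums converge absolutely. We set $X^*=\sum X(n)^*T^{-n}$ and $\tau(X)=\tr X(0)$. The finite sums generate a $C^*$-algebra $\cA$ on which $\tau$ is a faithful trace. For $y\in\R^2$ let
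\[
X_y=\sum_ne^{y\cdot n}X(n)T^n,\qquad \|X\|_y=\sum_ne^{y\cdot n}\|X(n)\|.
\]
The map $X\mapsto X_y$ is multiplicative, and $(X^*)_y=(X_{-y})^*$. We call $X$ \emph{summable at} $y$ if $\|X\|_y<\infty$, and \emph{analytic on} an open convex set if it is summable at each point of that set. If no set is named, we mean some neighborhood of $0$. Let $\fA_\rho$ be the Banach algebra of series with $\sum e^{\rho|n|}\|X(n)\|<\infty$.

A \emph{walk} is an analytic unitary element of $\cA$, and a \emph{Hamiltonian} is an analytic self-adjoint one. We write $\Sigma(X)$ for the spectrum. For example, the two-dimensional walk behind the UAMO \cite[Section~3]{CFO} is
\begin{equation}\label{e:uamo}
W_{\lambda_1,\lambda_2}=S_{\lambda_1}(U)\,C_0\,S_{\lambda_2}(V)\,C_0,\quad
S_\lambda(U)=\begin{bmatrix}\lambda U&-\lambda'\\ \lambda'&\lambda U^*\end{bmatrix},\quad
C_0=\frac1{\sqrt2}\begin{bmatrix}1&i\\-i&-1\end{bmatrix},
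\end{equation}
where $\lambda'=\sqrt{1-\lambda^2}$.

Fix $R\in\mathrm{SL}(2,\Z)$ of finite order $q$, so that $q\in\{1,2,3,4,6\}$. Fix also a unitary matrix $\Theta$ with $\Theta^q$ scalar. Then
\[
\gamma(X)=\sum_n\Theta X(n)\Theta^*\,T^{Rn}
\]
is a trace-preserving automorphism with $\gamma^q=\mathrm{id}$. We call $X$ \emph{symmetric} if $\gamma(X)=X$. The case $q=4$ is the quarter turn of the square lattice, and $q=3,6$ are the rotations of the triangular lattice.

Fix $\rho>0$. Let $\fH$ be the real Banach space of coefficient sequences $h$ of the symmetric self-adjoint elements of $\fA_\rho$. This space does not depend on $\Phi$. On each orbit of $\{\pm R^l\}$ in $\Z^2$ choose a basis for the elements of $\fH$ supported there. This gives real coordinates $h_1,h_2,\dots$ on $\fH$.

\begin{definition}
A subset of $\fH$ is \emph{negligible} if it is covered by countably many closed sets, each with the following property: for some $a\ne b$, it meets every plane parallel to the $(h_a,h_b)$-plane in a set of area zero.
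\end{definition}

A negligible set is meager. By Fubini's theorem, it also has probability zero whenever the coordinates are independent random variables with absolutely continuous laws.

Finally, let $W^0(\Phi)$ be a family of symmetric walks, for $\Phi$ in an open interval $I$, whose coefficients form a $C^1$ curve in $\fA_\rho$. We may take $W^0=1$ and $I=\R$. For $h\in\fH$ put
\begin{equation}\label{e:family}
H(h,\Phi)=\sum_nh(n)T^n,\qquad W(h,\Phi)=(1+iH)(1-iH)^{-1}W^0(\Phi).
\end{equation}
These walks are symmetric; their analyticity follows from Lemma~\ref{l:inv}.

\subsection{Results}

\begin{theorem}\label{t:main}
Suppose $q\ge3$. There is a negligible set $\mathcal N\subset\fH$ such that the following hold for every $h\notin\mathcal N$.
\begin{enumerate}
\item For every irrational $\Phi\in\R$, the spectrum of $H(h,\Phi)$ is a Cantor set of zero Lebesgue measure.
\item For every irrational $\Phi\in I$, the spectrum of $W(h,\Phi)$ is a Cantor set of zero Lebesgue measure.
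\end{enumerate}
\end{theorem}

For specific models we use a more flexible symmetry. Let $S\in\mathrm{GL}(2,\Z)$ interchange the two coordinate axes. Put $X^S=\sum X(n)T^{Sn}$ if $\det S=1$, and $X^S=\sum X(n)^\top T^{Sn}$ if $\det S=-1$. We call $X$ \emph{self-dual} if $X^S=YXY^{-1}$ for some such $S$ and some analytic invertible $Y$.

\begin{theorem}\label{t:examples}
Let $\Phi$ be irrational. In each of the following cases the spectrum is a Cantor set of zero Lebesgue measure.
\begin{enumerate}
\item Any self-dual Hamiltonian $U+U^*+V+V^*+H'$ with $d=1$ and $\sum_n10^{|n|_\infty}|H'(n)|\le1$.
\item Any self-dual walk within distance $\varepsilon$ of $W_{\lambda,\lambda}$ in $\fA_\rho$. Here $0<\lambda<1$, and $\rho,\varepsilon>0$ depend only on $\lambda$.
\item The kicked Harper operator $e^{-i\kappa(U+U^*)/2}e^{-i\kappa(V+V^*)/2}$ with $0<\kappa\le3/4$.
\item The part in $[2kB,(2k+2)B]$ of the operator
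\[
(-i\nabla-\mathbf A)^2+\varepsilon(\cos2\pi x_1+\cos2\pi x_2)\quad\text{on }L^2(\R^2),\qquad \operatorname{curl}\mathbf A=B=2\pi/|\Phi|.
\]
Here $k\ge0$, the Laguerre polynomial $L_k$ does not vanish at $2\pi^2/B$, and $0<|\varepsilon|<\varepsilon_0(B,k)$.
\end{enumerate}
In cases {\rm(a)--(c)} the spectral type on $\ell^2(\Z^2)\otimes\C^d$ is purely singular continuous.
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item The set $\mathcal N$ cannot be omitted. The direct sum of $U+U^*+\lambda(V+V^*)$ and its quarter turn is symmetric, with $q=4$ and $\Theta$ exchanging the summands. For $\lambda\ge0$ its spectrum has measure $4|1-\lambda|$; see \cite{AK,Las}.
\item In the usual notation for the kicked Harper model, $\hbar=2\pi\Phi$ and $\kappa=K/\hbar$.
\item We do not prove Theorem~\ref{t:main} within a class of fixed finite range, and we do not treat $\kappa>3/4$.
\end{enumerate}
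\end{remark}

We now describe the two ingredients. The logarithm of the Fuglede--Kadison determinant of $X\in\cA$ is
\[
\ell(X)=\inf_{\varepsilon>0}\tfrac12\tau\bigl(\log(X^*X+\varepsilon)\bigr)\in[-\infty,\infty).
\]
For analytic $Z$ we set $\Lambda_Z(y)=\ell(Z_y)$.

\begin{theorem}\label{t:global}
Let $\Phi$ be irrational, let $Z$ be analytic on an open convex set $\cB$, and suppose $\Lambda_Z\not\equiv-\infty$.
\begin{enumerate}
\item $\Lambda_Z$ is finite and convex. Locally it is the maximum of finitely many affine functions with gradients in $\Z^2$.
\item $Z_y$ is invertible if and only if $\Lambda_Z$ is differentiable at $y$.
\item If the open convex set $\Omega_m=\{y:\nabla\Lambda_Z(y)=m\}$ is nonempty, there is a single series $G_m$, analytic on $\Omega_m$, with $ZG_m=G_mZ=1$.
\end{enumerate}
\end{theorem}

Let $W$ be a walk and $\zeta\in\partial\D$. If $\ell(W-\zeta)>-\infty$, we define $P(\zeta)$ to be the subdifferential of $\Lambda_{W-\zeta}$ at $0$. It is a convex lattice polygon, possibly degenerate, and it is a single point exactly when $\zeta\notin\Sigma(W)$. We will see that it is centrally symmetric, and we write $m^*$ for the vertex opposite to $m$. We call $\zeta$ \emph{critical} if $P(\zeta)$ is defined and has nonempty interior.

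\begin{theorem}\label{t:kotani}
Let $\Phi$ be irrational and let $W$ be a walk. For Lebesgue almost every $\zeta\in\partial\D$, the polygon $P(\zeta)$ is defined, and the series $G_m+G_{m^*}$ associated with $W-\zeta$ is the same for all its vertices $m$.
\end{theorem}

Theorem~\ref{t:main} is a consequence of the next statement, which also covers models with no symmetry.

\begin{theorem}\label{t:acritical}
Let $q$ be arbitrary. For $h$ outside a negligible set and every irrational $\Phi\in I$, the spectrum of $W(h,\Phi)$ has no isolated points, and its critical points form a set of zero Lebesgue measure.
\end{theorem}

\subsection{Connection to One-Dimensional Operators}

For $\theta\in\R/2\pi\Z$, we represent $U$ on $\ell^2(\Z)\otimes\C^d$ as the shift $\delta_j\mapsto\delta_{j+1}$, and $V$ as multiplication by $e^{i(\theta+j\alpha)}$, where $\alpha=2\pi\Phi$. We write $X(\theta)$ for the image of $X$, and $X(\theta;j,l)$ for its kernel. For \eqref{e:uamo} this gives the UAMO. We have
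\begin{equation}\label{e:kernel}
X_{(s,t)}(\theta;j,l)=e^{s(j-l)}X(\theta-it;j,l),\qquad X(\theta;j+1,l+1)=X(\theta+\alpha;j,l),
\end{equation}
and $\tau(X)$ is the mean over $\theta$ of $\tr X(\theta;0,0)$. For irrational $\Phi$ the algebra $\cA$ is simple. Hence every representation is faithful, and our results describe the spectrum of each $X(\theta)$. Since $T^n\mapsto T^{Sn}$ is an automorphism for $S\in\mathrm{SL}(2,\Z)$, we may change the basis of $\Z^2$ freely.

We use the following standard facts about $\ell$; see \cite{FK,Bro}.
\begin{enumerate}[label={\rm(D\arabic*)}]
\item $\ell(XY)=\ell(X)+\ell(Y)$ and $\ell(X^*)=\ell(X)$. If $X$ has a nontrivial kernel in $\ell^2(\Z^2)\otimes\C^d$, then $\ell(X)=-\infty$.
\item On invertible elements $\ell$ is pluriharmonic, with differential $\Re\tau(X^{-1}dX)$.
\item $\ell$ is plurisubharmonic on $\cA$.
\end{enumerate}
Since $\tau$ is a faithful trace, an element of $\cA$ that is bounded below is invertible.

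\section{Classification of Complexified Behavior}\label{s:global}

From now on $\Phi$ is irrational unless stated otherwise. Let $Z$ be analytic on $\cB$, and write $\Lambda=\Lambda_Z$. Define $Z_w$ for complex $w$ with $\Re w\in\cB$ by the same formula as $Z_y$. It is holomorphic in $w$, and
\begin{equation}\label{e:gauge}
Z_{y+i\xi}=e^{i\xi\cdot x}Z_ye^{-i\xi\cdot x}.
\end{equation}
By (D3), $\Lambda$ is convex. So it is finite everywhere or identically $-\infty$.

\subsection{Points of Invertibility}

\begin{lemma}\label{l:inv}
If $Z_y$ is invertible, there is a series $G$, analytic near $y$, with $ZG=GZ=1$. Near $y$, the function $\Lambda$ is affine with gradient
\begin{equation}\label{e:slope}
m=\sum_nn\tr\bigl(G(-n)Z(n)\bigr)\in\Z^2.
\end{equation}
\end{lemma}

We call $m$ the \emph{slope} of $Z$ at $y$. It is additive under products. Being an integer vector, it is constant under analytic deformations that keep $Z_y$ invertible.

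\begin{proof}
For $\Re w$ near $y$, the inverse of $Z_w$ exists, is holomorphic, and satisfies \eqref{e:gauge}. Its $n$th coefficient therefore has the form $e^{w\cdot n}G(n)$. These coefficients are bounded uniformly in $n$ for $w$ near $y$, so $G$ is analytic near $y$. By (D2), $\nabla\Lambda=\Re m$ there.

To see that $m_1\in\Z$, assume $y=0$, and let $\chi$ be the projection onto the sites $j\ge0$. By Calder\'on's index formula, the trace of $G(\theta)[\chi,Z(\theta)]$ is minus the Fredholm index of $\chi Z(\theta)\chi$. It is thus a continuous integer-valued function of $\theta$, and its mean is $m_1$. A change of basis gives $m_2\in\Z$.
\end{proof}

\subsection{Finite Sections}

Let $X^N(\theta)$ be the compression of $X(\theta)$ to the $M=2N+1$ sites $[-N,N]$.

\begin{lemma}\label{l:sections}\leavevmode
\begin{enumerate}
\item Let $\cK\subset\cA$ be compact, and suppose $\ell<b$ on $\cK$. For large $N$, the determinant and all first minors of $X^N(\theta)$ have modulus at most $e^{bM}$, for all $X\in\cK$ and all real $\theta$.
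\item If $Y\ge0$, the mean over $\theta$ of $\log\det Y^N(\theta)$ is at least $M\ell(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Given $X\in\cK$, choose $\varepsilon\in(0,1)$ with $\frac12\tau(\log(X^*X+\varepsilon))<b$. In terms of singular values, the determinant and the first minors are at most $\varepsilon^{-1/2}\det((X^N)^*X^N+\varepsilon)^{1/2}$. Moreover,
\[
M^{-1}\log\det\bigl((X^N)^*X^N+\varepsilon\bigr)\longrightarrow\tau\bigl(\log(X^*X+\varepsilon)\bigr)
\]
uniformly in $\theta$. To see this, approximate the logarithm by polynomials and $X$ by finite sums, and use unique ergodicity of the rotation. The left side is equicontinuous in $X$, so compactness gives the claim.

(b) Apply Jensen's inequality in each eigenvector of $Y^N(\theta)$. It shows that $\log\det(Y^N(\theta)+\varepsilon)$ is at least the trace of the compression of $\log(Y(\theta)+\varepsilon)$. The mean of that trace is $M\tau(\log(Y+\varepsilon))\ge M\ell(Y)$. Now let $\varepsilon\downarrow0$.
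\end{proof}

\begin{lemma}\label{l:cartan}
Let $0<t<1$, and let $v\ge0$ be superharmonic and $2\pi$-periodic on $|\Im\theta|<t$, with mean at most $\beta$ on $\R$. There is $t'$ with $|t'|\le t/4$ such that $\sup_{\theta\in\R}v(\theta-it')\le C\beta/t$, where $C$ is absolute.
\end{lemma}

\begin{proof}
Divide the circle into arcs $I_j$ of length between $t/8$ and $t/4$. Choose $\theta_j\in I_j$ at which $v$ is at most its mean over $I_j$. Then $\sum v(\theta_j)\le C\beta/t$.

On the disc of radius $t$ about $\theta_j$, write $v$ as a nonnegative harmonic function plus a Green potential. For $|z-\theta_j|<t/2$, Harnack's inequality bounds the harmonic part by three times its central value. For the same $z$, the Green function satisfies
\[
g(z,\xi)\le Cg(\theta_j,\xi)\Bigl(1+\log^+\frac t{|\Im z-\Im\xi|}\Bigr).
\]
Hence the mean over $|t'|\le t/4$ of $\sup_{\theta\in I_j}v(\theta-it')$ is at most $Cv(\theta_j)$. Sum over $j$.
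\end{proof}

\begin{prop}\label{p:dense}
If $\Lambda$ is finite and differentiable at $y$, then $Z_{y'}$ is invertible for some $y'$ arbitrarily close to $y$.
\end{prop}

\begin{proof}
Assume $y=0$. Put $Y=Z^*Z$ and $L=\ell(Y)$. By (D1),
\[
\ell(Y_{y'})=\Lambda(y')+\Lambda(-y')=L+o(|y'|).
\]
Fix $s>0$ so small that $Y$ is summable on $[-2s,2s]^2$ and $\ell(Y_{(\pm s,0)})<L+s/20$. For small $t$ we then have, for all $|t'|\le t$,
\[
\ell(Y_{(\pm s,t')})<L+s/20,\qquad \ell(Y_{(0,t')})<L+\delta(t),
\]
with $0<\delta(t)=o(t)$. Fix $t$ so small that also $C\delta(t)/t<s/20$, with $C$ as in Lemma~\ref{l:cartan}.

Let $N$ be large. By Lemma~\ref{l:sections} and \eqref{e:kernel}, the function $v=M(L+\delta(t))-\log|\det Y^N(\theta)|$ is nonnegative on $|\Im\theta|<t$ and has mean at most $M\delta(t)$ on $\R$. Lemma~\ref{l:cartan} gives $t'$ such that $Y'=Y_{(0,t')}$ satisfies
\[
|\det Y'^N(\theta)|\ge e^{M(L-s/20)}\qquad\text{for all real }\theta.
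\]
The compressions of $Y_{(\pm s,t')}$ are conjugate to $Y'^N$ by the diagonal matrices $e^{\pm sj}$. Cramer's rule and Lemma~\ref{l:sections}(a), applied to them, give
\[
\|(Y'^N(\theta))^{-1}(j,l)\|\le C e^{Ms/10}e^{-s|j-l|}.
\]
By \eqref{e:kernel}, the same bound holds on every translate of $[-N,N]$.

For $\psi\in\ell^2$ and $j\in\Z$, solve for $\psi(j)$ on the interval $[j-N,j+N]$. The kernel of $Y'(\theta)$ is $O(e^{-2s|j-l|})$, so
\[
|\psi(j)|\le C_N\sum_{|l-j|\le N}|(Y'(\theta)\psi)(l)|+Ce^{Ms/10}\sum_{|l-j|>N}e^{-s|j-l|}|\psi(l)|,
\]
with $C$ independent of $N$. For large $N$ the last convolution has norm less than $1/2$. Thus $Y'=(Z^*)_{(0,t')}Z_{(0,t')}$ is bounded below. So is $Z_{(0,t')}$, which is therefore invertible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:global}]
A finite convex function is differentiable almost everywhere. So the open set on which $Z_y$ is invertible is dense, and on it $\Lambda$ is locally affine with integer gradient. Gradients are locally bounded, and a supporting affine function is determined by its gradient. This proves (a).

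Suppose $Z$ is invertible with slope $m$ at both $y$ and $y'$, with inverses $G$ and $G'$. Let $A$ be a finite sum. For small complex $\varepsilon$, the element $Z+\varepsilon A$ also has slope $m$ at both points. By convexity,
\[
\Lambda_{Z+\varepsilon A}(y)-m\cdot y=\Lambda_{Z+\varepsilon A}(y')-m\cdot y'.
\]
Differentiating in $\varepsilon$ gives $\tau(AG)=\tau(AG')$, so $G=G'$. This series is summable on a dense subset of $\Omega_m$. Since $\|G\|_y$ is convex in $y$, it is summable on all of $\Omega_m$. This proves (c), and (b) follows from (c) and Lemma~\ref{l:inv}.
\end{proof}

\subsection{Two Consequences}

We call $X$ \emph{tempered at} $y$ if $\|X(n)\|\le C_\varepsilon e^{-y\cdot n+\varepsilon|n|}$ for every $\varepsilon>0$. The set of such $y$ is convex, and $G_m$ is tempered on the closure of $\Omega_m$. Multiplying by the inverse from Lemma~\ref{l:inv} gives the following.

\begin{lemma}\label{l:liouville}
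If $X$ is tempered at $y$, $ZX=0$, and $Z_y$ is invertible, then $X=0$.
\end{lemma}

Let $W$ be a walk, and suppose $P=P(\zeta_0)$ is defined. Near the origin,
\begin{equation}\label{e:support}
\Lambda_{W-\zeta_0}(y)=\ell(W-\zeta_0)+\max_{m\in P}m\cdot y.
\end{equation}

\begin{lemma}\label{l:cont}
Let $\cK$ be a compact subset of an open ball about $0$ on which \eqref{e:support} holds. Then $\Lambda_{W-z}\to\Lambda_{W-\zeta_0}$ uniformly on $\cK$ as $z\to\zeta_0$. Let $P'$ be $P$, an edge, or a vertex. If for all $y\in\cK$ the maximum in \eqref{e:support} is attained only in $P'$, then for $z$ near $\zeta_0$ all slopes of $W-z$ on $\cK$ lie in $P'$.
\end{lemma}

\begin{proof}
Convergence holds on the dense set where $(W-\zeta_0)_y$ is invertible. By convexity it is locally uniform. Hence the subgradients on $\cK$ approach $P'$, and a lattice point close enough to $P'$ belongs to $P'$.
\end{proof}

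\section{The Reflectionless Identity}\label{s:kotani}

Let $W$ be a walk. We call its slope $\iota$ at $0$ the \emph{index} of $W$. For $|z|<1$, the slope of $W-z$ at $0$ is also $\iota$. For $|\zeta|=1$ we have $(W-\zeta)^*=-\bar\zeta W^{-1}(W-\zeta)$, so near $0$
\[
\Lambda_{W-\zeta}(-y)=\Lambda_{W-\zeta}(y)-\iota\cdot y.
\]
Thus $P(\zeta)=\iota-P(\zeta)$ and $m^*=\iota-m$, and $\Omega_{m^*}=-\Omega_m$ near $0$. Inverting the formula for the adjoint at a point of $\Omega_{m^*}$ gives $G_m^*=-\zeta G_{m^*}W=-\zeta(1+\zeta G_{m^*})$. That is,
\begin{equation}\label{e:adjoint}
\zeta G_m-(\zeta G_m)^*=1+\zeta(G_m+G_{m^*}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:kotani}]
Put $G(z)=(W-z)^{-1}$ for $|z|<1$. We have $\ell(W-z)=\int\log|w-z|\,d\nu(w)$ for a finite measure $\nu$ on $\partial\D$, so $\ell(W-\zeta)$ is finite for almost every $\zeta$. For a finite sum $A$, the function $\tau(AG(z))$ is the Cauchy transform of a finite measure, so it has finite nontangential limits almost everywhere. Fix $\zeta$ at which $\ell(W-\zeta)$ is finite and these limits exist for a countable basis of such $A$, hence for all of them.

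Write $z_\eta=(1-\eta)\zeta$. Cauchy's estimate gives
\begin{equation}\label{e:little}
\eta\,\tau\bigl(AG(z_\eta)^2\bigr)\to0\qquad(\eta\downarrow0).
\end{equation}
Since $|w-z_\eta|^2=(1-\eta)|w-\zeta|^2+\eta^2$, we have $\ell(W-z_\eta)\to\ell(W-\zeta)$. The derivative in $\eta$ is bounded, so
\begin{equation}\label{e:linear}
\ell(W-z_\eta)=\ell(W-\zeta)+O(\eta).
\end{equation}

Let $m$ be a vertex of $P(\zeta)$, and fix $y\in\Omega_m$. Let $A$ be a self-adjoint finite sum with $\|A\|\le1/4$. For small complex $t$ and $|u|<1$ set
\[
Z(t,u)=W-\zeta\bigl(1+it(1+uA)\bigr),\qquad c(t,u)=\Lambda_{Z(t,u)}(y)-m\cdot y.
\]
The function $c$ is pluriharmonic, and $c(0,u)=\ell(W-\zeta)$. The slope of $Z(t,u)$ at $y$ is $m$, so convexity gives
\[
f(t,u):=\ell(Z(t,u))-c(t,u)\ge0.
\]
Moreover, $f$ is pluriharmonic wherever $\|1+it(1+uA)\|<1$.

Consider $f_\eta(t,u)=f(\eta t,u)/\eta$ on the polydisc $|t-i|<1/4$, $|u|<1$. For small $\eta$ these functions are nonnegative and pluriharmonic. By \eqref{e:linear} they are bounded at $(i,0)$. By Harnack's inequality they form a normal family, and $f(i\eta,u)=O(\eta)$ for each $u$.

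Let $u$ be real. Then $1+uA\ge3/4$, so $f(\cdot,u)$ is harmonic on a disc $|t-ir|<r$. In the variable $-1/t$ this disc is a half-plane. The bound $f(i\eta,u)=O(\eta)$ says that the Herglotz representation there is the Poisson integral of a finite measure. It follows that $f_\eta(t,u)\to a(u)\Im t$ for some $a(u)\ge0$. Consequently
\[
\bigl(\partial_{\Re t}\partial_{\Re u}f\bigr)(i\eta,0)=\bigl(\partial_{\Re t}\partial_{\Re u}f_\eta\bigr)(i,0)\longrightarrow0.
\]
By (D2), the same derivative of $\ell(Z(t,u))$ at $(i\eta,0)$ equals
\[
\Im\bigl(\zeta\tau(AG(z_\eta))\bigr)+\Re\bigl(i\eta\zeta^2\tau(AG(z_\eta)^2)\bigr),
\]
and that of $c$ tends to $\Im(\zeta\tau(AG_m))$. In view of \eqref{e:little},
\[
\Im\bigl(\zeta\tau(AG_m)\bigr)=\lim_{\eta\downarrow0}\Im\bigl(\zeta\tau(AG(z_\eta))\bigr).
\]
The right side does not depend on $m$. Since $A$ is arbitrary, the left side of \eqref{e:adjoint} does not depend on $m$ either.
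\end{proof}

Let $m$ be a vertex of $P(\zeta_0)$, and fix $y_m\in\Omega_m$. For all complex $z$ near $\zeta_0$, the element $W-z$ is invertible with slope $m$ at $y_m$. Its inverse $G_m(z)$ has holomorphic coefficients.

\begin{definition}
A critical point $\zeta_0$ is \emph{transparent} if, for all complex $z$ near $\zeta_0$, the series $G_m(z)+G_{m^*}(z)$ is the same for all vertices $m$ of $P(\zeta_0)$.
\end{definition}

\begin{prop}\label{p:transparent}
Almost every critical point is transparent.
\end{prop}

\begin{proof}
There are countably many lattice polygons. For each polygon $P$ with nonempty interior, consider the $\zeta$ with $P(\zeta)=P$ that satisfy the conclusion of Theorem~\ref{t:kotani}. All but countably many points of this set are accumulation points of it. At such a point, Theorem~\ref{t:global}(c) and the identity theorem give transparency.
\end{proof}

\section{Zero-Measure Cantor Spectrum for Self-Dual Models}\label{s:selfdual}

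Let $\Diamond$ be the convex hull of $\pm e_1$ and $\pm e_2$.

\begin{prop}\label{p:diamond}
If $P(\zeta_0)=\Diamond$, then $\zeta_0$ is not transparent.
\end{prop}

\begin{proof}
Here $\iota=0$. Take $z$ near $\zeta_0$ with $|z|<1$, and let $\Omega_m$ refer to $W-z$. By Lemma~\ref{l:cont}, on a fixed ball about $0$,
\[
\Lambda_{W-z}(y)=\max\{c_m+m\cdot y:\ m=0,\pm e_1,\pm e_2\},
\]
where the five constants are close to one another. The slope at the origin is $0$, so $\Omega_0$ is a small nonempty open rectangle.

Suppose $\zeta_0$ is transparent. Then
\[
\Pi:=G_{e_1}(z)-G_{e_2}(z)=G_{-e_2}(z)-G_{-e_1}(z).
\]
By the first expression, $\Pi$ is tempered at the upper right corner of $\Omega_0$. By the second, it is tempered at the lower left corner. So it is tempered at the center, where $W-z$ is invertible. As $(W-z)\Pi=0$, Lemma~\ref{l:liouville} gives $\Pi=0$. This contradicts \eqref{e:slope}, because the two inverses have different slopes.
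\end{proof}

\begin{theorem}\label{t:criterion}
Let $X$ be a self-dual Hamiltonian, or a self-dual walk of index zero. Suppose $X$ is analytic on a convex neighborhood of the four points $\pm re_j$, where $r>0$. Suppose that for each $z\in\Sigma(X)$ the element $X-z$ is invertible at $\pm re_j$ with slope $\pm e_j$. Then $\Sigma(X)$ is a Cantor set of zero Lebesgue measure, and $X$ has purely singular continuous spectrum.
\end{theorem}

\begin{proof}
Let $z\in\Sigma(X)$. The function $\Lambda_{X-z}$ is finite, so $z$ is not an eigenvalue, by (D1). In particular $z$ is not isolated.

Let $P$ be the subdifferential of $\Lambda_{X-z}$ at $0$. If $X$ is a Hamiltonian, put $W=(1+iX)(1-iX)^{-1}$ and $\zeta=(1+iz)/(1-iz)$. Then $W-\zeta$ is a constant multiple of $(X-z)(1-iX)^{-1}$. Deforming $X$ to $0$ shows that $1\pm iX$ have slope zero at the origin. So $W$ has index zero and $P=P(\zeta)$. In both cases, therefore, $P=-P$ and $P\ne\{0\}$.

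Let $m$ be a vertex of $P$. Monotonicity of the subdifferential gives $(e_1-m)\cdot y\ge0$ for all $y$ near $re_1$. Hence $m_1\le1$, with equality only if $m_2=0$. The other three points give similar conditions, so $P\subset\Diamond$. By self-duality and (D1), $P$ is invariant under a map that interchanges the axes. Thus $P=\Diamond$. By Propositions~\ref{p:transparent} and~\ref{p:diamond}, the spectrum has measure zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:examples}]
(a) Take $r=\log9$. On the spectrum $|z|\le5$. At $y=re_1$ the operator $X-z$ is $9U$ plus terms of total norm at most $\frac19+2+5+1<9$. So it is invertible with slope $e_1$. The other three points are treated in the same way.

(b) Write $W_{\lambda,\lambda}=S_\lambda(U)Q$, where $Q=C_0S_\lambda(V)C_0$. The diagonal entries of $Q$ are $\lambda(V+V^*)/2\pm i\lambda'$. They are invertible with slope zero on the line $y_2=0$. The factor $S_\lambda(U)$ is invertible with slope zero at every $y$, so we may replace $W_{\lambda,\lambda}-\zeta$ by $Q-\zeta S_\lambda(U)^{-1}$.

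Multiply the second row of this matrix on the left by $U^{-1}$, and evaluate at $y=re_1$. As $r\to\infty$ the result converges, uniformly in $\Phi$ and $\zeta$, to a triangular matrix with diagonal entries $Q_{11}$ and $-\zeta\lambda$. So for large $r$ the element $W_{\lambda,\lambda}-\zeta$ is invertible at $re_1$ with slope $e_1$. At $-re_1$, multiply the first row by $U$ instead.

If $S$ exchanges the two coordinates and $\sigma_3=\mathrm{diag}(1,-1)$, then $W_{\lambda,\lambda}^S=\sigma_3C_0W_{\lambda,\lambda}C_0\sigma_3$. This handles $\pm re_2$. The four slopes and the vanishing of the index persist under small perturbations in $\fA_{2r}$, uniformly in $\Phi$.

(c) Put $C_U=(U+U^*)/2$ and $C_V=(V+V^*)/2$, and call the walk $W$. Its quarter turn is $e^{i\kappa C_U}We^{-i\kappa C_U}$. The conjugating factor is invertible with slope zero at every $y$. Hence $W$ is self-dual, and it suffices to consider $\pm re_1$. The index is zero, as we see by letting $\kappa\to0$.

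The spectrum consists of points $e^{-iE}$ with $|E|\le2\kappa\le3/2$, and
\[
e^{i\kappa C_U}(W-e^{-iE})=\bigl(e^{-i\kappa C_V}-1\bigr)-\bigl(e^{i(\kappa C_U-E)}-1\bigr).
\]
Choose $r$ with $\kappa\sinh r=3$. At $\pm re_1$ the first term on the right has norm at most $3/4$. There $\kappa C_U-E$ is a function of $U$ that traces an ellipse with center $-E$ and semiaxes $3$ and $\sqrt{9+\kappa^2}<3.1$. This ellipse encloses $0$ and no other point of $2\pi\Z$, and its distance from $2\pi\Z$ is at least $3/2$. If $|e^{iw}-1|\le3/4$, then $\dist(w,2\pi\Z)\le\log4<3/2$. So the second term is a function of $U$ of modulus greater than $3/4$, with winding number $\pm1$. It dominates the first, and Theorem~\ref{t:criterion} applies.

(d) In cyclotron and guiding center variables, the operator is
\[
B(2\mathsf n+1)\otimes1+\frac\varepsilon2\sum_{|n|=1}D_n\otimes T^n .
\]
Here $\mathsf n$ is the number operator of an oscillator, the $D_n$ are unitary, and the $T^n$ act in a representation of the algebra with flux $\pm\Phi$. For $|n|=1$, the $k$th diagonal element of $D_n$ is $c=e^{-\pi^2/B}L_k(2\pi^2/B)\ne0$. A quarter turn of $n$ conjugates $D_n$ by $e^{\pm i\pi\mathsf n/2}$.

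We work in the Banach algebra of series with bounded operator coefficients and weight $10^{|n|_\infty}$. For small $\varepsilon$, the Riesz projection $\sQ_\varepsilon$ around $(2k+1)B$ is given by a convergent Neumann series in this algebra. The unitary
\[
\bigl(\sQ_\varepsilon\sQ_0+(1-\sQ_\varepsilon)(1-\sQ_0)\bigr)\bigl(1-(\sQ_\varepsilon-\sQ_0)^2\bigr)^{-1/2}
\]
is analytic in $\varepsilon$ and maps the range of $\sQ_0$ onto that of $\sQ_\varepsilon$. It conjugates the relevant part of the operator to
\[
(2k+1)B+\tfrac12\varepsilon c\,(U+U^*+V+V^*+H'),
\]
where $H'$ is scalar and has weighted norm $O(\varepsilon)$. Each step commutes with the quarter turn, so $H'$ is invariant under it. Now apply (a).
\end{proof}

\section{Instability of Transparent Crossings}\label{s:crossing}

Let $\zeta_0$ be a transparent point of a walk $W\in\fA_{\rho'}$, and take the points $y_m$ in the ball $|y|<\rho'$. List the vertices of $P(\zeta_0)$ clockwise as $m_a$, $a\in\Z/2k\Z$. Then $k\ge2$ and $m_{a+k}=m_a^*$. For $z$ near $\zeta_0$ write
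\[
Z=W-z,\qquad G_a=G_{m_a}(z),\qquad v_a=m_a-m_{a-1}.
\]
The vectors $v_1,\dots,v_k$ are pairwise nonparallel. By transparency,
\begin{equation}\label{e:Pi}
\Pi_a:=G_a-G_{a-1}=G_{a+k-1}-G_{a+k}.
\end{equation}
We have $Z\Pi_a=\Pi_aZ=0$, and $\Pi_a\ne0$ by \eqref{e:slope}. We identify series with their kernels on $\Z^2$ when convenient.

\subsection{Decomposition by Growth Rates}

\begin{lemma}\label{l:split}
There is $r_0\in(0,\rho'/2)$ with the following property. Given $\delta_0>0$, for all $z$ close enough to $\zeta_0$, each $\Pi_a$ is a finite sum of nonzero series $\Pi_{a,i}$ such that:
\begin{enumerate}
\item $Z\Pi_{a,i}=\Pi_{a,i}Z=0$.
\item $\Pi_{a,i}$ is tempered on the segment $L_{a,i}=\{y:v_a\cdot y=t_{a,i},\ |y|\le r_0\}$. The numbers $t_{a,i}$ are distinct for fixed $a$, and $|t_{a,i}|\le\delta_0$.
\item There is a half-plane, with boundary transversal to $v_a$ and independent of $z$, whose indicator $\chi_a$ satisfies $\Pi_a[Z,\chi_a]\Pi_{a,i}=-\Pi_{a,i}$.
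\end{enumerate}
\end{lemma}

\begin{proof}
Change the basis so that $v_a$ is a positive multiple of $e_1$. This changes $r_0$ and $\delta_0$ by bounded factors. The edge from $m_{a-1}$ to $m_a$ is now the top edge. Fix $r>0$ such that \eqref{e:support} holds on a ball containing $[-2r,2r]^2$. Let $\delta\ll r$, and put
\[
K^\pm=\{y:|y_1|\le4\delta,\ r/2\le\pm y_2\le r\}.
\]
By Lemma~\ref{l:cont}, for $z$ near $\zeta_0$ all slopes of $Z$ on $K^+$ lie on the top edge, and those on $K^-$ lie on the bottom edge. So $Z$ is invertible on $K^\pm$ off finitely many vertical segments. On $K^+$ the inverse is $G_a$ for $y_1\ge\delta$ and $G_{a-1}$ for $y_1\le-\delta$. On $K^-$ the corresponding inverses are $G_{a+k-1}$ and $G_{a+k}$. The two expressions in \eqref{e:Pi} therefore give, for $\Pi=\Pi_a$,
\begin{equation}\label{e:line}
\|\Pi(n)\|\le Ce^{\delta|n_1|-r|n_2|}.
\end{equation}

\smallskip\noindent\textbf{Step 1: A finite-dimensional cocycle.}
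By \eqref{e:line}, the kernel $\Pi(\theta;j,l)$ is holomorphic on the strip $|\Im\theta|<r$. It is $O(e^{\delta|j-l|})$, locally uniformly in $\theta$. Let $\cX$ be the Hilbert space of sequences with $\sum e^{-4\delta|j|}|\psi(j)|^2<\infty$. Let $\chi$ be the indicator of $j\ge0$, and put
\[
J(\theta)=[Z(\theta),\chi],\qquad \sP(\theta)=-\Pi(\theta)J(\theta).
\]
The kernel of $\sP(\theta)$ is $O(e^{\delta|j|-r|l|})$. So $\sP$ is a holomorphic family of compact operators on $\cX$, and $Z(\theta)\sP(\theta)=0$.

Suppose $t=-\Im\theta$ lies in $(r/2,r)$, and let $\psi\in\cX$ solve $Z(\theta)\psi=0$. Then $J\psi=Z\chi\psi=-Z(1-\chi)\psi$. The sequences $e^{-3\delta j}\chi\psi$ and $e^{3\delta j}(1-\chi)\psi$ are square summable. Using the inverses at $(-3\delta,t)$ and $(3\delta,t)$, we get
\begin{equation}\label{e:reproduce}
G_{a-1}J\psi=\chi\psi,\qquad G_aJ\psi=-(1-\chi)\psi,\qquad\text{so}\quad \Pi J\psi=-\psi.
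\end{equation}
For these $\theta$, then, $\sP(\theta)$ is a projection onto the kernel of $Z(\theta)$ in $\cX$. Let $\mathsf S\psi(j)=\psi(j+1)$. It follows that
\[
\sP^2=\sP,\qquad \sP(\theta+\alpha)\mathsf S\sP(\theta)=\mathsf S\sP(\theta),\qquad \sP(\theta)\Pi(\theta;\cdot,0)=\Pi(\theta;\cdot,0).
\]
These identities extend to the whole strip by analyticity.

The ranges of $\sP(\theta)$ form a holomorphic vector bundle of finite positive rank over an annulus. Such a bundle is trivial \cite[Theorem~30.4]{For}. Let $b(\theta)$ be a periodic holomorphic frame. There are periodic holomorphic matrices $M$ and $c$, with $M$ invertible, such that
\[
\mathsf Sb(\theta)=b(\theta+\alpha)M(\theta),\qquad \Pi(\theta;\cdot,0)=b(\theta)c(\theta).
\]
Let $b_0(\theta)$ be the entry of $b(\theta)$ at site $0$, and let $M_j$, $j\in\Z$, be the iterates of the cocycle $M$. The entry of $b(\theta)$ at site $j$ is $b_0(\theta+j\alpha)M_j(\theta)$. Since $\|\mathsf S^j\|\le e^{2\delta|j|}$, we have $\|M_j(\theta)\|\le Ce^{2\delta|j|}$ locally uniformly. Regard $b_0$, $c$, and $M$ as series in $V$, and put $\sM=UM$. Then
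\begin{equation}\label{e:realize}
\Pi=b_0\Bigl(\sum_{j\in\Z}\sM^j\Bigr)c.
\end{equation}

\smallskip\noindent\textbf{Step 2: The growth rates do not depend on $y_2$.}
Let $Z'=1-\sM$, which is analytic on $|y_2|<r$. For $y_1<-2\delta$ it has the inverse $\sum_{j\ge0}\sM^j$, and $\Lambda_{Z'}=0$ there. For $y_1>2\delta$ it has the inverse $-\sum_{j<0}\sM^j$.

Suppose $y\in K^\pm$, $|y_2|<r$, and $Z_y$ is invertible. We claim that $Z'_y$ is invertible. A continuous invertible matrix cocycle over a minimal base has an exponential dichotomy if it has no nonzero bounded orbit \cite{SS}. A dichotomy for $e^{y_1}M(\cdot-iy_2)$ makes $Z'_y$ invertible. So if the claim failed, there would be a real $\theta$ and $\xi\ne0$ with $e^{y_1j}M_j(\theta-iy_2)\xi$ bounded in $j$. Then $e^{y_1j}[b(\theta-iy_2)\xi](j)$ would be a nonzero bounded solution of $Z_y(\theta)\psi=0$. This is impossible, because the inverse of $Z_y(\theta)$ has an exponentially decaying kernel.

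Hence, on $K^\pm$, the continuous function $\Lambda_{Z'}$ is affine between vertical segments. It vanishes on the leftmost piece, so it is independent of $y_2$ on $K^+$ and on $K^-$. A convex function of $y_2$ that is constant near both ends of an interval is constant. So $\Lambda_{Z'}$ depends only on $y_1$ on the whole strip $|y_2|<r$. By Theorem~\ref{t:global}, $Z'$ is invertible off finitely many lines $y_1=t_i$, where $-2\delta\le t_1<\dots<t_s\le2\delta$.

\smallskip\noindent\textbf{Step 3: The decomposition.}
Let $G'_0,\dots,G'_s$ be the inverses of $Z'$ on the complementary strips, from left to right. Put
\[
\Pi_{a,i}=b_0(G'_{i-1}-G'_i)c.
\]
By \eqref{e:realize} these series sum to $\Pi$. The $i$th is tempered on the line $y_1=t_i$, $|y_2|<r$, which gives (b).

The columns of $(G'_{i-1}-G'_i)(\theta)$ are annihilated by $Z'(\theta)$, so they are orbits of $M$. Hence the columns of $\Pi_{a,i}(\theta;\cdot,0)$ lie in the range of $b(\theta)$, and $Z\Pi_{a,i}=0$. Next, for $1\le l<s$, let
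\[
F=\sum_{i\le l}\Pi_{a,i}Z=-\sum_{i>l}\Pi_{a,i}Z.
\]
Use the first expression for $n_1\le0$ and the second for $n_1>0$. They show that $F$ is summable for $t_l<y_1<t_{l+1}$, $|y_2|<r$. This open set contains points where $Z$ is invertible, and $ZF=0$. So $F=0$, which completes (a).

For (c), let $\chi_a$ be the indicator of $x_1\ge0$ in $\Z^2$, and let $\psi$ be a column of the kernel of $\Pi_{a,i}$. Then $\chi_a\psi$ is summable with the weight $e^{y\cdot x}$ for $y=(-3\delta,3r/4)$, and $(1-\chi_a)\psi$ is summable for $y=(3\delta,3r/4)$. So the calculation \eqref{e:reproduce} applies. Finally, discard the $\Pi_{a,i}$ that vanish.
\end{proof}

By part (b), the coefficients of $\Pi_{a,i}$ are bounded by a multiple of
\begin{equation}\label{e:conc}
\exp\bigl(-c\dist(n,\R v_a)+C\delta_0|n|\bigr),
\end{equation}
with $c$ and $C$ independent of $\delta_0$. We fix $\delta_0$ small. Then $\Pi_{a,i}A\Pi_{a',i'}$ converges absolutely for $A\in\fA_{\rho'}$ and $1\le a\ne a'\le k$, and its coefficients grow at a rate $O(\delta_0)$.

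Put $J_a=[Z,\chi_a]$. Its kernel decays exponentially off the diagonal and away from the boundary of the half-plane. So, in absolute value, each row of $\Pi_{a,i}J_a$ and each column of $J_a\Pi_{a,i}$ decays at an exponential rate independent of $\delta_0$. These bounds justify the regroupings below.

\begin{lemma}\label{l:orth}
For $1\le a,a'\le k$, both $\Pi_{a,i}J_a\Pi_{a',i'}$ and $\Pi_{a',i'}J_a\Pi_{a,i}$ equal $-\Pi_{a,i}$ if $(a,i)=(a',i')$, and vanish otherwise.
\end{lemma}

\begin{proof}
If $a\ne a'$, both terms of
\[
\Pi_{a,i}J_a\Pi_{a',i'}=(\Pi_{a,i}Z)\chi_a\Pi_{a',i'}-\Pi_{a,i}\chi_a(Z\Pi_{a',i'})
\]
converge absolutely, and they vanish by Lemma~\ref{l:split}(a). If $a=a'$ and $i\ne i'$, the product of a row of $\Pi_{a,i}$ and a column of $\Pi_{a,i'}$ decays exponentially on one of the two half-planes, because $t_{a,i}\ne t_{a,i'}$. The same argument then applies with $\chi_a$ or with $1-\chi_a$. The reversed product is treated in the same way. The diagonal case now follows from Lemma~\ref{l:split}(c).
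\end{proof}

\subsection{Symmetric Perturbations}

Transparency implies that
\begin{equation}\label{e:Psi}
\Psi_z:=G_1+G_{k+1}-G_0-G_k
\end{equation}
vanishes. The derivative of $\Psi_z$ with respect to $W$, in the direction $A\in\fA_{\rho'}$, is $-\cD_z(A)$, where
\[
\cD_z(A)=G_1AG_1+G_{k+1}AG_{k+1}-G_0AG_0-G_kAG_k.
\]

\begin{prop}\label{p:rank}
Suppose $W$ is symmetric. For every $z$ near $\zeta_0$ with $|z|<1$, there is a symmetric finite sum $A$ with $\cD_z(A)\ne0$. If $z$ ranges over infinitely many such values, the entries of the coefficients of $\cD_z(A)$ span an infinite-dimensional space of functionals on the symmetric elements of $\fA_{\rho'}$.
\end{prop}

\begin{proof}
Let $\Pi'=\Pi_2+\dots+\Pi_k$. By \eqref{e:Pi},
\[
G_1=G_0+\Pi_1,\qquad G_k=G_0+\Pi_1+\Pi',\qquad G_{k+1}=G_0+\Pi'.
\]
Substituting term by term in the sums that define $\cD_z$ gives
\[
\cD_z(A)=-\Pi_1A\Pi'-\Pi'A\Pi_1.
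\]
Suppose this vanishes for all symmetric finite sums $A$. Put $X=\Pi_{1,1}$ and $Y=\Pi_{2,1}$. Multiply by $XJ_1$ on the left and by $J_2Y$ on the right. By Lemma~\ref{l:orth},
\begin{equation}\label{e:vanish}
XAY=0\qquad\text{for all symmetric finite sums }A.
\end{equation}

The segments $L_{1,1}$ and $L_{2,1}$ cross at a point $y^*$ interior to both. Since $|z|<1$, the operator $Z$ is invertible at $0$. As $X\ne0$, Lemma~\ref{l:liouville} shows that $y^*\ne0$. By Lemma~\ref{l:split}(b),
\[
e^{y^*\cdot n}\|X(n)\|\le C_\varepsilon e^{-c\dist(n,\R v_1)+\varepsilon|n|}
\]
for every $\varepsilon>0$, and similarly for $Y$ with $v_2$. The two lines are transversal, so
\begin{equation}\label{e:conv}
\sum_n\|X(n)\|\,\|Y(n'-n)\|\le C_\varepsilon e^{-y^*\cdot n'+\varepsilon|n'|}\qquad(n'\in\Z^2).
\end{equation}

Choose a matrix $B$ and $n_0\in\Z^2$ such that $X(n)BY(n_0-n)\ne0$ for some $n$. For $p\in\Z^2$ consider the symmetric element
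\begin{equation}\label{e:Ap}
A_p=\sum_{l=0}^{q-1}\gamma^l(BT^p)=\sum_{l=0}^{q-1}\Theta^lB\Theta^{-l}\,T^{R^lp}.
\end{equation}
We examine the coefficient of $XA_pY$ at $p+n_0$. The term $l=0$ contributes $\omega(p,n_0)F(p)$, where
\begin{equation}\label{e:F}
F(p)=\sum_ne^{-2\pi i\Phi\,n\wedge p}\,\omega(n,n_0)\,X(n)BY(n_0-n).
\end{equation}
This sum converges absolutely. Since $\Phi$ is irrational, distinct $n$ give distinct characters of $p$. So $F$ is a nonzero almost periodic function on $\Z^2$.

By \eqref{e:conv}, the term with index $l\ne0$ is $O\bigl(e^{-y^*\cdot(p-R^lp)+\varepsilon|p|}\bigr)$ for every $\varepsilon>0$. Choose an $R$-invariant inner product on $\R^2$, and let $p^*\ne0$ represent the functional $y^*$ in it. For $0<l<q$, the isometry $R^l$ fixes no nonzero vector. Hence
\[
y^*\cdot(p^*-R^lp^*)=\langle p^*,p^*-R^lp^*\rangle>0.
\]
So all terms with $l\ne0$ tend to zero as $p\to\infty$ in an open cone around $p^*$. By \eqref{e:vanish}, $F$ tends to zero in that cone. But the Fourier coefficients of $F$ are limits of means over large squares placed anywhere. Thus $F=0$, a contradiction.

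For the last assertion, note that $\cD_z((W-z)A)=A\Psi_z=0$. So each entry $\varphi$ of a coefficient of $\cD_z$ satisfies $\varphi(WA)=z\varphi(A)$. Multiplication by $W$ preserves the symmetric elements, and nonzero eigenfunctionals with distinct eigenvalues are linearly independent.
\end{proof}

\section{Typical Models and Consequences}\label{s:typical}

We now let $\Phi$ vary over all of $I$. The product of series depends on $\Phi$ only through $\omega(n,n')$, whose derivative is $O(|n||n'|)$. So the product is $C^1$ in $\Phi$, at the cost of an arbitrarily small loss in the domain of analyticity. By the Neumann series, having an analytic inverse near a given compact convex set of $y$ is an open condition on $(Z,\Phi)$. By the resolvent identity, the inverse is $C^1$ there. In particular, $W(h,\Phi)$ and its inverses of the kind used above are locally $C^1$ in $(h,\Phi)$.

\begin{lemma}\label{l:negl}
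Let $\mathcal U\subset\fH\times I$ be open, let $F:\mathcal U\to\R^2$ be $C^1$, and let $a\ne b$. The projection to $\fH$ of the set
\[
\{(h,\Phi)\in\mathcal U:\ F=0,\ \det\partial F/\partial(h_a,h_b)\ne0\}
\]
is negligible.
\end{lemma}

\begin{proof}
The set is a countable union of closed sets on which $\Phi$ stays in a compact subinterval. Their projections are closed. If we fix all coordinates other than $h_a$ and $h_b$, the set becomes a $C^1$ curve in the variables $(h_a,h_b,\Phi)$. Its projection to the plane has area zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:acritical}]
Fix $(h,\Phi)$ with $\Phi$ irrational, and write $W=W(h,\Phi)$. Choose a rational $\rho'\in(0,\rho/2)$ with $(1-iH)^{-1}\in\fA_{2\rho'}$. The derivative of \eqref{e:family} with respect to $h$ is
\[
\dot W=2i(1-iH)^{-1}\dot H(1-iH)^{-1}W^0.
\]
This map is an isomorphism of the space of symmetric elements of $\fA_{\rho'}$. So the derivatives in the coordinate directions span, over $\C$, a dense subspace of that space.

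\smallskip\noindent\textbf{Critical points.}
Suppose the critical points of $W$ do not form a null set. By Proposition~\ref{p:transparent}, there is a transparent point $\zeta_0$. Take the $y_m$ rational, and let $z$ range over the points near $\zeta_0$ with rational coordinates and $|z|<1$. The real and imaginary parts of the entries of the coefficients of \eqref{e:Psi} extend to $C^1$ functions near $(h,\Phi)$, defined through the inverses at the points $y_m$. They vanish at $(h,\Phi)$. By Proposition~\ref{p:rank}, two of them have a nonzero Jacobian with respect to some pair $(h_a,h_b)$.

Thus $(h,\Phi)$ belongs to a set as in Lemma~\ref{l:negl}. That set is determined by $\rho'$, the points $y_m$, two values of $z$, the two entries, and $a,b$; its domain $\mathcal U$ is the open set where the required inverses exist. There are countably many such choices. So the values of $h$ that occur, for any irrational $\Phi$, form a negligible set.

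\smallskip\noindent\textbf{Isolated points.}
Suppose $\zeta_0$ is isolated in $\Sigma(W)$. Take a circle with rational center and radius that separates it from the rest of the spectrum. Decrease $\rho'$ so that the resolvents on this circle lie in $\fA_{2\rho'}$. The Riesz projection $\sQ$ and the series
\[
\Xi=W\sQ-\mu\sQ,\qquad \mu=\tau(W\sQ)/\tau(\sQ),
\]
are $C^1$ near $(h,\Phi)$, and $\Xi$ vanishes at that point. Differentiating in $h$ there gives
\[
\sQ\,\dot\Xi\,\sQ=\sQ\dot W\sQ-\dot\mu\,\sQ.
\]

We claim that the elements $\sQ A\sQ$, with $A$ a symmetric finite sum, span an infinite-dimensional space. Use \eqref{e:Ap} and \eqref{e:F} with $X=Y=\sQ$. As $\sQ$ decays exponentially, the terms with $l\ne0$ tend to zero as $p\to\infty$. So the coefficient of $\sQ A_p\sQ$ at $p+n_0$ is $\omega(p,n_0)F(p)+o(1)$, which does not tend to zero. The elements $\sQ A_p\sQ$ are bounded in $\cA$. On a bounded subset of a finite-dimensional subspace of $\cA$, the coefficients tend to zero uniformly at infinity. This proves the claim.

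Hence the derivative of $\Xi$ in $h$ has infinite rank. We conclude with Lemma~\ref{l:negl} as before, since there are countably many choices of circle, $\rho'$, entries, and coordinates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $h$ outside the negligible set of Theorem~\ref{t:acritical}, and let $W=W(h,\Phi)$ with $\Phi$ irrational. For almost every $\zeta\in\Sigma(W)$, the polygon $P(\zeta)$ is defined and is not a point. Since $(\gamma X)_y=\gamma(X_{R^\top y})$, symmetry gives $\Lambda_{W-\zeta}(R^\top y)=\Lambda_{W-\zeta}(y)$ near $0$. Hence $RP(\zeta)=P(\zeta)$. For $q\ge3$ the matrix $R$ has no real eigenvector, so $P(\zeta)$ is not a segment. Thus almost every point of $\Sigma(W)$ is critical.

By Theorem~\ref{t:acritical}, the compact set $\Sigma(W)$ has measure zero and no isolated points. This proves (b). For (a), apply (b) with $W^0=1$ and $I=\R$; then $\Sigma(W)$ is the image of $\Sigma(H)$ under a M\"obius map. Let $\mathcal N$ be the union of the two negligible sets.
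\end{proof}

\begin{thebibliography}{99}

\bibitem{Avi} A.~Avila. Global theory of one-frequency Schr\"odinger operators. \emph{Acta Math.} 215:1--54, 2015.

\bibitem{AJM} A.~Avila, S.~Jitomirskaya, and C.~A. Marx. Spectral theory of extended Harper's model and a question by Erd\H{o}s and Szekeres. \emph{Invent. Math.} 210:283--339, 2017.

\bibitem{AJS} A.~Avila, S.~Jitomirskaya, and C.~Sadel. Complex one-frequency cocycles. \emph{J. Eur. Math. Soc.} 16:1915--1935, 2014.

\bibitem{AK} A.~Avila and R.~Krikorian. Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles. \emph{Ann. Math.} 164:911--940, 2006.

\bibitem{Azb} M.~Ya. Azbel. Energy spectrum of a conduction electron in a magnetic field. \emph{Sov. Phys. JETP} 19:634--645, 1964.

\bibitem{BHJ} S.~Becker, R.~Han, and S.~Jitomirskaya. Cantor spectrum of graphene in magnetic fields. \emph{Invent. Math.} 218:979--1041, 2019.

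\bibitem{BJK1} S.~Becker, S.~Jitomirskaya, and I.~Krasovsky. Critical almost Mathieu operator: hidden singularity, gap continuity, and the Hausdorff dimension of the spectrum. arXiv:1909.04429.

\bibitem{BJK2} S.~Becker, S.~Jitomirskaya, and I.~Krasovsky. Hidden singularity and fractal dimensions for extended Harper operators. arXiv:2610.35822.

\bibitem{BF} D.~S. Borgnia and M.~Faust. The Dry Ten Martini Problem at criticality. arXiv:2112.06869v3.

\bibitem{BFL} D.~S. Borgnia, M.~Faust, and L.~Li. Persistence of unitary almost Mathieu operator gaps: ten dry Martinis, five on the rim. arXiv:2610.42120.

\bibitem{Bro} L.~G. Brown. Lidskii's theorem in the type II case. In \emph{Geometric Methods in Operator Algebras}, pages 1--35. Longman, 1986.

\bibitem{CFO} C.~Cedzich, J.~Fillman, and D.~C. Ong. Almost everything about the unitary almost Mathieu operator. \emph{Commun. Math. Phys.} 403:745--794, 2023. arXiv:2112.03216.

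\bibitem{FOZ} J.~Fillman, D.~C. Ong, and Z.~Zhang. Spectral characteristics of the unitary critical almost-Mathieu operator. \emph{Commun. Math. Phys.} 351:525--561, 2017.

\bibitem{FPT} M.~Forsberg, M.~Passare, and A.~Tsikh. Laurent determinants and arrangements of hyperplane amoebas. \emph{Adv. Math.} 151:45--70, 2000.

\bibitem{For} O.~Forster. \emph{Lectures on Riemann Surfaces}. Springer, 1981.

\bibitem{FK} B.~Fuglede and R.~V. Kadison. Determinant theory in finite factors. \emph{Ann. Math.} 55:520--530, 1952.

\bibitem{GJ} L.~Ge and S.~Jitomirskaya. Hidden subcriticality, symplectic structure, and universality of sharp arithmetic spectral results for type I operators. Preprint, 2024.

\bibitem{GJY} L.~Ge, S.~Jitomirskaya, and J.~You. The supercritical Ten Martini Problem. arXiv:2611.13068.

\bibitem{GKP} T.~Geisel, R.~Ketzmerick, and G.~Petschel. Metamorphosis of a Cantor spectrum due to classical chaos. \emph{Phys. Rev. Lett.} 67:3635--3638, 1991.

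\bibitem{GS} M.~Goldstein and W.~Schlag. Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues. \emph{Geom. Funct. Anal.} 18:755--869, 2008.

\bibitem{HS} B.~Helffer and J.~Sj\"ostrand. Semi-classical analysis for Harper's equation III: Cantor structure of the spectrum. \emph{M\'em. Soc. Math. France} 39:1--124, 1989.

\bibitem{Hof} D.~R. Hofstadter. Energy levels and wave functions of Bloch electrons in rational and irrational magnetic fields. \emph{Phys. Rev. B} 14:2239--2249, 1976.

\bibitem{Kot} S.~Kotani. Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators. In \emph{Stochastic Analysis}, pages 225--247. North-Holland, 1984.

\bibitem{Las} Y.~Last. Zero measure spectrum for the almost Mathieu operator. \emph{Commun. Math. Phys.} 164:421--432, 1994.

\bibitem{LMWG} W.~Lawton, A.~S. Mouritzen, J.~Wang, and J.~Gong. Spectral relationships between kicked Harper and on-resonance double kicked rotor operators. \emph{J. Math. Phys.} 50:032103, 2009.

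\bibitem{LT} H.~Li and A.~Thom. Entropy, determinants, and $L^2$-torsion. \emph{J. Amer. Math. Soc.} 27:239--292, 2014.

\bibitem{LWYZ} X.~Li, Z.~Wang, J.~You, and Q.~Zhou. Transfer operators, canonical center dynamics, and spectral applications for long-range operators. arXiv:2606.29154.

\bibitem{SS} R.~J. Sacker and G.~R. Sell. Existence of dichotomies and invariant splittings for linear differential systems I. \emph{J. Differ. Equations} 15:429--458, 1974.

\bibitem{Yan} F.~Yang. Arithmetic spectral transition for the unitary almost Mathieu operator. arXiv:2512.24616.

\end{thebibliography}

\end{document}
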